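\documentclass[preprint,sort&compress,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\hh}{\mathrm{h}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}

\begin{document}
\begin{frontmatter}
\title{Smooth Free-boundary MHD Equilibria with Nested Pressure Surfaces in Prescribed Three-dimensional Coil Fields}
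\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth magnetohydrodynamic (MHD) equilibria with nested pressure surfaces and no continuous symmetry have recently been constructed inside specially designed solid tori. In a stellarator, however, the datum is the field of the external coils, and the plasma region is unknown. We solve this \emph{free-boundary} problem, for thin plasmas, in \emph{every} vacuum field having an elliptic closed field line with irrational rotational transform and nonzero magnetic well coefficient. The solutions are $C^\infty$ up to the free boundary, have nested pressure tori, carry no current sheet, and persist under all sufficiently small error fields. In particular, finitely many coils can hold an exact equilibrium of any knot type. The proof adapts to a static problem the Lagrangian two-layer structure that Jiang--Jiang--Zhao introduced for damped inviscid MHD: (1) the oscillation of the displacement along closed field lines is estimated first, under an \emph{a priori} bound on the whole displacement; (2) its average is determined afterwards, from the nondegeneracy of a Rankine vortex.
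\end{abstract}
\end{frontmatter}

\section{Introduction}

We study the following three-dimensional free-boundary problem for a static ideal plasma held by an external magnetic field:
\begin{equation}\label{FB}
\begin{cases}
\curl B\times B=\nabla p,\quad \Div B=0&\text{in }\Omega,\\
\curl (B-H)=0,\quad \Div (B-H)=0&\text{in }\R^3\setminus\overline\Omega,\\
B\cdot\vec{\mathbf n}=0,\quad p=0,\quad \llbracket B\rrbracket=0&\text{on }\partial\Omega,\\
B-H\to0&\text{as }|x|\to\infty.
\end{cases}
\end{equation}
The datum $H$ is a \emph{vacuum field}, that is, a smooth field with $\curl H=0$ and $\Div H=0$ on an open set $O\subset\R^3$. The unknowns are a solid torus $\Omega\Subset O$, the pressure $p$, and the field $B-H$ generated by the plasma, which is defined on all of $\R^3$. The vector $\vec{\mathbf n}$ is the unit normal and $\llbracket B\rrbracket$ is the jump across $\partial\Omega$, so surface currents are excluded. The main example is the field of a \emph{coil system},
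\begin{equation}\label{coils}
H(x)=\sum_{l=1}^N\frac{I_l}{4\pi}\oint_{\gamma_l}\frac{\mathrm{d}x'\times(x-x')}{|x-x'|^3},
\end{equation}
where the $\gamma_l$ are disjoint smooth embedded closed curves, $I_l\in\R$, and $O$ is the complement of the curves. Problem \eqref{FB} is then the basic equilibrium problem of stellarator theory \cite{Hel}. For confinement one wants the level sets of $p$ to be nested tori. Grad \cite{Grad} argued that, without symmetry, resonances on rational surfaces obstruct smooth solutions of this kind.

For the interior problem, in which the exterior field is ignored, Lortz \cite{Lortz} constructed mirror-symmetric equilibria with closed field lines; see also \cite{DEG}. Bruno--Laurence \cite{BL} obtained weak solutions with stepped pressure. Smooth counterexamples to Grad's conjecture were found recently by G\'omez-Serrano--Liehr--Taylor \cite{GLT} and Landreman \cite{Lan}. They were followed by further explicit families \cite{Issan,dLS}, equilibria of Seifert type \cite{PS}, and the equilibria of arbitrary knot type of Enciso--Pe\~nafiel-Tom\'as--Peralta-Salas \cite{EPP}.

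For the free-boundary problem, the two-dimensional and axisymmetric cases reduce to scalar elliptic equations; see \cite{Temam,CDG}. Without symmetry, the closest result is due to Enciso--Luque--Peralta-Salas \cite{ELP}. Starting from a nondegenerate analytic domain with constant pressure, they continue the field outwards and produce an external \emph{current sheet} that supports it. They point out that their method does not reach coils: when the sheet is replaced by finitely many wires, the boundary conditions hold only approximately. More generally, continuing an interior solution yields some external field, but does not allow one to prescribe it. As far as we know, no existence theorem with nested pressure surfaces is available for a prescribed field $H$ without symmetry. \emph{We prove such a theorem near every closed field line that satisfies two nondegeneracy conditions.}

Our method comes from a time-dependent problem. Jiang--Jiang--Zhao \cite{JJZ} proved global existence for damped inviscid MHD in a periodic slab by using Lagrangian coordinates in which the magnetic field is the derivative $\partial_1$ along closed field lines. They first close the estimates for $\partial_1$-derivatives, by Poincar\'e's inequality and the \emph{a priori} smallness of the displacement. Only then do they estimate the displacement itself. We begin by putting \eqref{FB} into a form that admits the same two steps.

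\subsection{Reformulation in Lagrangian coordinates}\label{sec:ref}

Let $H^0$ be a vacuum field with a closed field line $\Gamma$. After multiplying $H^0$ by a constant, $\Gamma=\Gamma(s)$ is an orbit of $H^0$ of least period $2\pi$. Suppose that its linearized return map has eigenvalues $e^{\pm2\pi i\iota_0}$ with $\iota_0$ irrational. We identify $\R^2$ with $\C$. By Lemma \ref{lem:nf}, there are tubular coordinates $x=\Psi(s,z)$, with $s\in\R/2\pi\mathbb Z$, $\Psi(s,0)=\Gamma(s)$ and $\det\nabla\Psi(s,0)=1$, in which the flow of $H^0$ reads
\begin{equation}\label{nf}
\dot s=1-w|z|^2+O(|z|^3),\qquad \dot z=i\iota_0z+O(|z|^3).
\end{equation}
Here $\iota_0$ is the rotational transform on $\Gamma$, and $2w$ is the magnetic well coefficient, usually written $V''(0)$. We call $\Gamma$ \emph{admissible} if, in addition to the irrationality of $\iota_0$, we have $w\neq0$.

Let $\iota=n/m$ be a continued fraction convergent of $\iota_0$. Thus $n$ and $m$ are coprime and $0<|\iota-\iota_0|<m^{-2}$. With $c_0:=\mathrm{length}(\Gamma)/2\pi$, put
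\begin{equation}\label{par}
\delta:=\iota-\iota_0,\quad \varepsilon:=|\delta|^{2/3},\quad \kappa:=\delta\varepsilon,\quad \lambda:=2\kappa/c_0,\quad L:=2\pi m/\varepsilon .
\end{equation}
These parameters satisfy
\begin{equation}\label{sizes}
|\kappa|=\varepsilon^{5/2},\qquad \delta^2=\varepsilon^3,\qquad |\kappa|L\leqslant2\pi/m,\qquad \varepsilon^2L\leqslant2\pi .
\end{equation}
The plasma will have radius of order $\varepsilon$. Since \eqref{FB} is invariant under dilations, we construct it in the stretched variable $x/\varepsilon$, where the external field is $H(\varepsilon\,\cdot)$. For $y=(y_1,y_\hh)\in\R\times\C$ with $|y_\hh|\leqslant2$, let
\[
\Phi(y):=\varepsilon^{-1}\Psi\big(\varepsilon y_1,\varepsilon e^{i\iota\varepsilon y_1}y_\hh\big),\qquad g(y):=\big(y_1+2\pi/\varepsilon,\ e^{-2\pi i\iota}y_\hh\big).
\]
For large $m$, the map $\Phi$ covers a solid torus, with deck group generated by $g$. The power $g^m$ is the translation by $L$ in $y_1$.

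Let $D$ be the unit disc and $M:=\R\times\overline D$. For a function $f$ on $M$ that is $L$-periodic in $y_1$, set
\[
\av f:=\frac1L\int_0^Lf\dd y_1,\qquad \cI f(y):=\frac1L\int_0^Lt\,(f-\av f)(y_1+t,y_\hh)\dd t .
\]
Then $\partial_1\cI f=f-\av f$ and $\av{\cI f}=0$.

We look for $L$-periodic functions $Z:M\to\C$ and $\sigma:M\to\R$ such that
\[
\zeta(y):=\Phi(y_1,Z(y))
\]
parametrizes $\overline\Omega$ and $B\circ\zeta=\sigma^{-1}\partial_1\zeta$. Fix $\rho_*\in(0,1)$ and a profile $P\in C^\infty(\R)$ with
\begin{equation}\label{prof}
P'<0\ \text{ on }(-\infty,\rho_*),\qquad P=0\ \text{ on }[\rho_*,\infty).
\end{equation}
With $e_1=(1,0,0)$, the Lagrangian pressure and current are defined by
\begin{equation}\label{cur}
\rho:=\frac{\av\sigma-1}{w\varepsilon^2},\qquad \tilde p:=\varepsilon^3P(\rho),\qquad j:=\lambda e_1+\big(\av\sigma e_1+\nabla\cI\sigma\big)\times\nabla\tilde p .
\end{equation}
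The second term of $j$ is the classical representation of the pressure-driven current on closed field lines, as used by Lortz \cite{Lortz}. Since $\av\sigma$ and $\tilde p$ are functions of $\rho=\rho(y_\hh)$, we have
\begin{equation}\label{jid}
\Div j=0,\qquad j\times e_1=\sigma\nabla\tilde p .
\end{equation}

Choose $\chi\in C_c^\infty(-3\pi/2,3\pi/2)$ with $\sum_{l\in\mathbb Z}\chi(\cdot+2\pi l)=1$, so that $\chi=1$ on $[-\pi/2,\pi/2]$. Write $K(x):=x/|x|^d$ for $x\in\R^d$, $d=2,3$, and define
\begin{align}
v(y)&:=\frac1{4\pi}\int_M\chi\big(\varepsilon(y_1-y_1')\big)\,(\nabla\zeta\,j)(y')\times K\big(\zeta(y)-\zeta(y')\big)\dd y',\label{v}\\
(\beta_1,\beta_\hh)&:=\big(\nabla\Phi(y_1,Z)\big)^{-1}\big(H(\varepsilon\zeta)+v\big).\label{beta}
\end{align}
The Lagrangian form of \eqref{FB} is the system
\begin{equation}\label{Lag}
\partial_1Z=\beta_\hh/\beta_1,\qquad \sigma=1/\beta_1\qquad\text{in }M.
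\end{equation}

To see this, let $Z$ and $\sigma$ be of class $C^{2,1/2}$ and suppose that
\begin{equation}\label{geo}
\begin{gathered}
\zeta\circ g=\zeta,\quad \sigma\circ g=\sigma,\quad \det\nabla\zeta>0,\\
\zeta\text{ embeds }M/g\text{ in }\R^3,\quad \tilde p=0\text{ near }\partial M.
\end{gathered}
\end{equation}
Define $\Omega:=\zeta(\R\times D)$, $p\circ\zeta:=\tilde p$ and $J\circ\zeta:=\nabla\zeta\,j/\det\nabla\zeta$. Let $B$ be the sum of $H(\varepsilon\,\cdot)$ and the Biot--Savart field of $1_\Omega J$. By \eqref{jid} and Piola's identity, $J$ is divergence-free. It is tangent to $\partial\Omega$ because $j=\lambda e_1$ near $\partial M$. Hence $B$ is continuous, $\Div B=0$, $\curl B=1_\Omega J$, and the Biot--Savart field tends to zero at infinity. By the choice of $\chi$,
\begin{equation}\label{Bz}
B\circ\zeta=H(\varepsilon\zeta)+v=\nabla\Phi(y_1,Z)\,(\beta_1,\beta_\hh).
\end{equation}
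If \eqref{Lag} also holds, then $B\circ\zeta=\sigma^{-1}\partial_1\zeta$. So $B$ is tangent to $\partial\Omega$, and for every $Y\in\R^3$,
\[
\big((J\times B)\circ\zeta\big)\cdot\nabla\zeta\,Y=\det(j,\sigma^{-1}e_1,Y)=\nabla\tilde p\cdot Y.
\]
Thus $J\times B=\nabla p$, and \eqref{FB} is satisfied.

\subsection{Main results}

The following notation is used throughout.

(1) Constants. We write $a\lesssim b$ if $a\leqslant cb$, where $c$ may depend on $H^0$, its domain, $\Psi$ and $P$, but not on $m$ or $H$. The symbol $o(1)$ refers to $m\to\infty$ and is uniform in $H$. We always take $m$ sufficiently large.

(2) Spaces. Let $M_t:=[t-1,t+1]\times\overline D$. For $l=1,2$, let $E^l$ be the real Banach space of $L$-periodic functions on $M$ with finite norm
\[
\|f\|_l:=\sup_{t\in\R}\|f\|_{C^{l,1/2}(M_t)}.
\]
Functions on $\overline D$ are regarded as functions independent of $y_1$. Products and compositions with smooth functions define smooth maps on $E^l$, with bounds independent of $L$. Moreover,
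\begin{equation}\label{poin}
\|\av f\|_l\leqslant\|f\|_l,\qquad \|\cI f\|_l\leqslant L\|f\|_l .
\end{equation}

(3) Unknowns. We write
\[
Z=y_\hh+\xi(y_\hh)+\eta(y),\qquad \sigma=1+w\varepsilon^2\big(|y_\hh|^2+q(y)\big),\qquad X:=(\eta,\xi,q).
\]
The ball $\mathbb B:=\{\|X\|_2<r_0\}$ has a small radius $r_0$ independent of $m$. The notation $f=\cO_l(a)$ means that $X\mapsto f$ is a $C^\infty$ map from $\mathbb B$ to $E^l$, and that this map and its first two Fr\'echet derivatives have norm $\lesssim a$ on $\mathbb B$.

(4) Projections. In $L^2(D;\R^2)$, let $\PP$ and $\PP_0$ be the orthogonal projections onto $\nabla H^1(D)$ and $\nabla H^1_0(D)$. They are bounded on $C^{2,1/2}(\overline D)$ by the Schauder estimates for the Neumann and Dirichlet problems \cite{GT}.

We state the results in the original, unstretched variable.

\begin{thm}\label{thm1}
Let $H^0$ be a vacuum field on an open set $O_0$, with an admissible closed field line $\Gamma$ of period $2\pi$, and let $P$ satisfy \eqref{prof}. There is $m_0$ with the following property. Let $n/m$ be a convergent of $\iota_0$ with $m\geqslant m_0$, and define $\delta$, $\varepsilon$ by \eqref{par}. Let $H=H^0$, or more generally let $H$ be any vacuum field on an open set $O\supset O_0$ such that
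\begin{equation}\label{err}
\sup\nolimits_{O_0}|H-H^0|\leqslant\delta^2 .
\end{equation}
Then \eqref{FB} has a solution $(\Omega,B,p)$ such that:
\begin{enumerate}
\item[(1)] $\Omega$ is a solid torus with $C^\infty$ boundary. It lies within distance $c\varepsilon$ of $\Gamma$ and is isotopic to a tubular neighbourhood of $\Gamma$. The field $B-H$ is continuous on $\R^3$ and is $C^\infty$ on both $\overline\Omega$ and $\R^3\setminus\Omega$. Moreover $0\leqslant p\in C_c^\infty(\Omega)$.
\item[(2)] The critical set of $p$ in $\{p>0\}$ is a single closed field line isotopic to $\Gamma$, on which $p$ has a transversally nondegenerate maximum. The levels $\{p=a\}$, $0<a<\max p$, are nested smooth tori around this axis. The set $\{p>0\}$ fills the fraction $\rho_*+o(1)$ of the volume of $\Omega$.
\item[(3)] Every field line in $\overline\Omega$ other than the axis closes after $m$ turns, with rotational transform $n/m$. On each such line,
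\[
p=\delta^2P\Big(\frac{U-1}{w\varepsilon^2}\Big),\qquad U:=\frac1{2\pi m}\oint\frac{\mathrm{d}l}{|B|}.
\]
\end{enumerate}
\end{thm}

The second result gives exact free-boundary equilibria in the coil setting that was left open in \cite{ELP}.

\begin{thm}\label{thm2}
For every knot type there is a coil system \eqref{coils} for which \eqref{FB} has a solution as in Theorem \ref{thm1}, with axis of that knot type. The same holds for all coil systems whose currents and curves are sufficiently close to those of this system, the curves being compared in $C^1$.
\end{thm}

\begin{rem}
No symmetry of $H$ is assumed, and $H$ need not have flux surfaces. The error field $H-H^0$ may contain harmonics that resonate with $n/m$.
\end{rem}

\begin{rem}
If $B$ is read as a velocity and $-p$ as the Bernoulli function, Theorem \ref{thm1} gives a steady Euler flow that consists of a vortex tube in a prescribed irrotational stream, with no vortex sheet.
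\end{rem}

\begin{rem}
The plasma is thin and its pressure is small. It carries a small net current, the current density jumps at $\partial\Omega$, and $p$ vanishes in an edge layer. We make no claim about thick plasmas, about stability, or about non-admissible field lines beyond those covered by \eqref{err}.
\end{rem}

We now outline the proof. The first equation in \eqref{Lag} has the form $\partial_1Z=i\kappa F$. Under the \emph{a priori} assumption $X\in\mathbb B$, a div--curl estimate in Lagrangian coordinates bounds $F$ with no loss of derivatives. The field lines have length of order $L\to\infty$, but $|\kappa|L\to0$ by the choice of $n/m$. Poincar\'e's inequality \eqref{poin} therefore makes the oscillating part $\eta$ small, whatever the average $\xi$ is. This is the first layer.

The first layer gives no information on $\xi$. In \cite{JJZ} the second layer is closed by decay in time. Here it is closed by the equation $\av F=0$. During its $m$ turns, a field line meets each elliptical cross-section in $m$ equally spaced orientations. The anisotropy averages out, and $\av F=0$ tends to the equation for a rigidly rotating planar vortex. The circular (Rankine) vortex solves the limit equation and is nondegenerate modulo relabelling. The part of $\av F=0$ that corresponds to relabelling follows from conservation of magnetic flux.

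The radius is chosen so that $\varepsilon^2\ll|\delta|\ll\varepsilon$. The first inequality lets the plasma current dominate the vacuum shear. The second lets the term $w|z|^2$ in \eqref{nf} determine the shape of the pressure surfaces.

Section \ref{sec:main} proves Theorem \ref{thm1}, apart from a regularity statement that is proved in Section \ref{sec:reg}. Section \ref{sec:coil} proves Theorem \ref{thm2}. The appendix collects the analytic tools.

\section{Proof of Theorem \ref{thm1}}\label{sec:main}

Put $F:=\beta_\hh/(i\kappa\beta_1)$. We shall solve \eqref{Lag} by finding a fixed point of the map $\cT=(\cT_1,\cT_2,\cT_3)$ given by
\begin{equation}\label{T}
\begin{gathered}
\cT_1(X):=i\kappa\,\cI F,\qquad \cT_2(X):=\PP\xi+\big(\PP-\tfrac12\PP_0\big)\av F,\\
\cT_3(X):=\frac{1/\beta_1-1}{w\varepsilon^2}-|y_\hh|^2 .
\end{gathered}
\end{equation}
No invariance under $g$ is imposed on $X$ at this stage.

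\subsection{Preliminary estimates}

Let $R_\vartheta$ be the planar rotation by $\vartheta$, and put
\[
G(s,\vartheta):=\nabla\Psi(s,0)\,\mathrm{diag}(1,R_\vartheta),\qquad G_t:=\nabla\Phi(t,0)=G(\varepsilon t,\iota\varepsilon t).
\]
These matrices have determinant one and lie in a fixed compact set. The map $(s,z)\mapsto\Psi(s,e^{i\iota s}z)$ has derivatives bounded independently of $m$. Hence
\begin{equation}\label{Phi}
|\nabla^l\Phi|\leqslant c_l\,\varepsilon^{l-1}\quad(l\geqslant1),\qquad \det\nabla\Phi=1+O(\varepsilon).
\end{equation}

\begin{lem}\label{lem:pre}
Under \eqref{err},
\begin{align}
\big(\nabla\Phi(y_1,Z)\big)^{-1}H(\varepsilon\zeta)&=\big(1-w\varepsilon^2|Z|^2,\,-i\kappa Z\big)+\cO_2(\varepsilon^3),\label{hest}\\
j/\lambda&=e_1+\cO_1(\varepsilon^{1/2}).\label{jest}
\end{align}
\end{lem}
\begin{proof}
Let $(H^s,H^z)$ be the components of $H$ in the coordinates $\Psi$. The components of $H(\varepsilon\,\cdot)$ in the chart $\Phi$ are
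\[
\big(H^s,\ e^{-i\iota s}(H^z-i\iota zH^s)\big)\quad\text{at }s=\varepsilon y_1,\ z=\varepsilon e^{i\iota s}y_\hh .
\]
The Cartesian components of $H-H^0$ are harmonic. So \eqref{err} bounds each derivative of $H-H^0$ near $\Gamma$ by a multiple of $\delta^2=\varepsilon^3$. By \eqref{nf}, the displayed vector therefore equals $(1-w\varepsilon^2|y_\hh|^2,-i\kappa y_\hh)$ plus a remainder that is $O(\varepsilon^3)$ together with each of its $y$-derivatives. Composition with $(y_1,Z)$ gives \eqref{hest}.

Next, $\rho=|y_\hh|^2+\av q$, so $\nabla\tilde p=\cO_1(\varepsilon^3)$. By \eqref{sizes} and \eqref{poin}, $\cI\sigma=w\varepsilon^2\cI q=\cO_2(1)$. Since $|\lambda|=2\varepsilon^{5/2}/c_0$, this proves \eqref{jest}.
\end{proof}

\begin{lem}\label{lem:v}
If $r_0$ is small enough, then $v=\cO_2(|\kappa|)$. For fixed $m$, the integral \eqref{v} is also a smooth $E^2$-valued function of $\zeta\in E^2$ and of the density $\nabla\zeta\,j\in E^1$, regarded as independent variables, near any pair arising from $X\in\mathbb B$.
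\end{lem}
\begin{proof}
Fix $t$ and let $y\in M_t$. Since $\Gamma$ is embedded, $|\Gamma(s)-\Gamma(s')|\gtrsim|s-s'|$ for $|s-s'|\leqslant7\pi/4$. Also $|\zeta(y')-\varepsilon^{-1}\Gamma(\varepsilon y_1')|\lesssim1$. Hence there is $R\geqslant2$, independent of $m$ and $t$, such that
\begin{equation}\label{far}
|\zeta(y)-\zeta(y')|\gtrsim|y_1'-t|\qquad\text{if }R\leqslant|y_1'-t|\leqslant7\pi/(4\varepsilon).
\end{equation}
The integrand of \eqref{v} vanishes for larger $|y_1'-t|$. Take $\chi_0\in C_c^\infty(-2R,2R)$ equal to $1$ on $[-R,R]$. Split $v$ into a near part and a far part by inserting $\chi_0(y_1'-t)$ and $1-\chi_0(y_1'-t)$.

Fix a smooth domain $Q$ with $(-2R,2R)\times D\subset Q\subset(-3R,3R)\times D$, and put $Q_t:=Q+te_1$. In the near part we have $\chi=1$. Its components are therefore linear combinations of components of $\cK_{Q_t}(\zeta)f$, where $\cK$ is the operator of Lemma \ref{lem:K} and $f$ is a component of $\chi_0\nabla\zeta\,j$. By \eqref{Phi}, $\zeta$ differs from an affine map with linear part $G_t$ by $O(r_0+\varepsilon)$ in $C^{2,1/2}(\overline{Q_t})$. By \eqref{jest}, $\nabla\zeta\,j=\cO_1(|\kappa|)$. Lemma \ref{lem:K} gives both assertions for the near part, uniformly in $t$.

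In the far part the kernel is smooth. By \eqref{far}, the $C^{2,1/2}(M_t)$ norm of $K(\zeta(\cdot)-\zeta(y'))$ is $O(|y_1'-t|^{-2})$, and the same holds for each of its Fr\'echet derivatives in $\zeta$. This bound is integrable over $|y_1'-t|\geqslant R$. Finally, finitely many of the sets $M_t$ cover a period.
\end{proof}

\subsection{Estimates along the field lines}

Write $b=(b_1,b_\hh):=(\nabla\Phi(y_1,Z))^{-1}v$. The first layer of estimates uses only the assumption $X\in\mathbb B$.

\begin{pro}\label{pro:first}
We have
\begin{gather}
F=-Z+\frac{b_\hh}{i\kappa}+\cO_2(\varepsilon^{1/2})=\cO_2(1),\label{Fest}\\
\cT_1=\cO_2(1/m),\qquad \cT_2=\cO_2(1),\qquad \cT_3=|Z|^2-|y_\hh|^2+\cO_2(\varepsilon^{1/2}).\label{Test}
\end{gather}
\end{pro}
\begin{proof}
Lemmas \ref{lem:pre} and \ref{lem:v} give $b=\cO_2(|\kappa|)$ and
\[
\beta_1=1-w\varepsilon^2|Z|^2+\cO_2(\varepsilon^{5/2}),\qquad \beta_\hh=-i\kappa Z+b_\hh+\cO_2(\varepsilon^3).
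\]
This proves \eqref{Fest} and the statements on $\cT_2$ and $\cT_3$. By \eqref{poin} and \eqref{sizes}, $\cT_1=\cO_2(|\kappa|L)=\cO_2(1/m)$.
\end{proof}

\subsection{Averaged estimates}

For the second layer we identify $\av F$ when $\eta=0$. Choose invertible $2\times2$ matrices $A(s)$, continuous and $2\pi$-periodic in $s$, such that $|A(s)z|$ is the distance from $\nabla\Psi(s,0)(0,z)$ to the line $\R\Gamma'(s)$. For $Z:\overline D\to\C$ close to the identity, define
\begin{align*}
\cC_{s,\vartheta}(Z)(y_\hh)&:=\frac{|\Gamma'(s)|}{\pi}\int_D\big(\nabla\log|A(s)R_\vartheta\,\cdot|\big)\big(Z(y_\hh)-Z(y_\hh')\big)\dd y_\hh',\\
\cC(Z)(y_\hh)&:=\frac1\pi\int_DK\big(Z(y_\hh)-Z(y_\hh')\big)\dd y_\hh' .
\end{align*}

\begin{lem}\label{lem:str}
Let $X=(0,\xi,q)\in\mathbb B$. Then, for every $t$,
\[
\big\|\lambda^{-1}b_\hh(t,\cdot)-\tfrac i2\,\cC_{\varepsilon t,\iota\varepsilon t}(Z)\big\|_2\lesssim\varepsilon^{1/3}.
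\]
\end{lem}
\begin{proof}
We compare $v/\lambda$ with the field of a straight column. Let
\[
\zeta^t(y):=G_t\,(y_1,Z(y_\hh)),\qquad v^t(y):=\frac1{4\pi}\int_MG_te_1\times K\big(\zeta^t(y)-\zeta^t(y')\big)\dd y' .
\]
On $\{|y_1-t|\leqslant\varepsilon^{-1/3}\}$, Taylor's formula and \eqref{Phi} show that $\zeta-\zeta^t$ is a constant plus $O(\varepsilon^{1/3})$ in $C^{2,1/2}$. On the same set, \eqref{jest} gives $\nabla\zeta\,j/\lambda=G_te_1+O(\varepsilon^{1/3})$ in $C^{1,1/2}$.

Split both integrals as in the proof of Lemma \ref{lem:v}, and take norms in $C^{2,1/2}(M_t)$. The near parts differ by $O(\varepsilon^{1/3})$, by the Lipschitz bound in Lemma \ref{lem:K}. The far parts over $|y_1'-t|\leqslant\varepsilon^{-1/3}$, where $\chi=1$, differ by $O(\varepsilon^{1/3})$ by the mean value theorem. Each of the two remaining tails is bounded by $c\int_{\varepsilon^{-1/3}}^\infty r^{-2}\dd r$. Since $\nabla\Phi(y_1,Z)=G_t+O(\varepsilon)$ in $C^{2,1/2}(M_t)$, we obtain
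\[
\|b/\lambda-G_t^{-1}v^t\|_{C^{2,1/2}(M_t)}\lesssim\varepsilon^{1/3}.
\]

It remains to compute $v^t$. Put $e:=G_te_1=\Gamma'(\varepsilon t)$. For $z\in\C$, let $z_\perp$ be the part of $G_t(0,z)$ orthogonal to $e$. Then
\[
\frac1{4\pi}\int_\R e\times K\big(G_t(r,z)\big)\dd r=\frac{e\times z_\perp}{2\pi|e|\,|z_\perp|^2}=:G_t(a_1,a_\hh).
\]
Since $\det G_t=1$, every $z'\in\C$ satisfies
\[
(iz')\cdot a_\hh=\det\big(e,G_t(0,z'),G_t(a_1,a_\hh)\big)=\frac{|e|}{2\pi}\,\frac{z'_\perp\cdot z_\perp}{|z_\perp|^2}.
\]
Hence $a_\hh=i\frac{|e|}{2\pi}\nabla_z\log|z_\perp|$, where $|z_\perp|=|A(\varepsilon t)R_{\iota\varepsilon t}z|$. Take $z=Z(y_\hh)-Z(y_\hh')$ and integrate over $y_\hh'\in D$.
\end{proof}

\begin{lem}\label{lem:avg}
Uniformly for $X=(0,\xi,q)\in\mathbb B$,
\[
\|\av F-(\cC(Z)-Z)\|_2\lesssim\varepsilon^{1/3}+1/m .
\]
\end{lem}
\begin{proof}
With $A=A(s)R_\vartheta$ we have $\cC_{s,\vartheta}(Z)=\pi^{-1}|\Gamma'(s)|A^{\mathrm T}\cK_D(AZ)1$. By Lemma \ref{lem:K}, this is a uniformly Lipschitz function of $\vartheta$ with values in $C^{2,1/2}(\overline D)$, provided $r_0$ is small.

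Write $\varepsilon t=s+2\pi l$ with $0\leqslant s<2\pi$ and $0\leqslant l<m$. Because $n$ and $m$ are coprime, the $m$ angles $\iota s+2\pi nl/m$ are equally spaced on the circle. Comparing a Riemann sum with its integral, we get
\[
\frac1L\int_0^L\cC_{\varepsilon t,\iota\varepsilon t}(Z)\dd t=\frac1{4\pi^2}\int_0^{2\pi}\!\!\int_0^{2\pi}\cC_{s,\vartheta}(Z)\dd\vartheta\dd s+O(1/m)
\]
in $C^{2,1/2}(\overline D)$. The mean of $\log|A(s)R_\vartheta z|$ over $\vartheta$ is $\log|z|$ plus a constant. So the first term on the right equals $c_0\,\cC(Z)$. Since $\lambda c_0/2=\kappa$, the claim follows from Lemma \ref{lem:str} and \eqref{Fest}.
\end{proof}

\begin{pro}\label{pro:second}
At $X=0$, the map $\cT_2$ and its derivatives with respect to $\xi$ and $q$ are $o(1)$ in norm.
\end{pro}
\begin{proof}
Put
\[
\mathcal Q(\xi):=\PP\xi+\big(\PP-\tfrac12\PP_0\big)\big(\cC(y_\hh+\xi)-y_\hh-\xi\big).
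\]
Since $\PP\PP_0=\PP_0\PP=\PP_0$, we have
\begin{equation}\label{PP}
(\PP-\tfrac12\PP_0)(\PP+\PP_0)=(\PP+\PP_0)(\PP-\tfrac12\PP_0)=\PP .
\end{equation}
Lemma \ref{lem:rank} therefore gives $\mathcal Q(0)=0$ and $\mathcal Q'(0)=0$.

By Lemma \ref{lem:avg}, the difference $\mathcal E(\xi,q):=\cT_2(0,\xi,q)-\mathcal Q(\xi)$ is bounded on the ball by a number $a_m=o(1)$. Its second derivative is bounded uniformly in $m$, by \eqref{Test} and Lemma \ref{lem:K}. Taylor's formula gives $\|\mathcal E'(0)\|\lesssim a_m/r+r$ for $0<r<r_0$. Take $r=a_m^{1/2}$.
\end{proof}

\subsection{Solution of the Lagrangian system}

\begin{pro}\label{pro:fix}
There is $r_1\in(0,r_0)$, independent of $m$, such that $\cT$ has exactly one fixed point $X$ with $\|X\|_2\leqslant r_1$. It satisfies $\|X\|_2=o(1)$, and $\mathrm{Id}-\cT'(X)$ is invertible. The corresponding pair $(Z,\sigma)$ satisfies \eqref{Lag} and \eqref{geo}, and $\av Z$ is a gradient.
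\end{pro}
\begin{proof}
(1) \emph{Existence.} By Propositions \ref{pro:first} and \ref{pro:second}, $\cT(0)=o(1)$, the second derivative $\cT''$ is uniformly bounded, and $\cT'(0)=\Lambda+o(1)$, where
\[
\Lambda(\eta,\xi,q):=\big(0,\ \partial_\eta\cT_2(0)\eta,\ 2y_\hh\cdot(\xi+\eta)\big).
\]
The operator $\Lambda$ is uniformly bounded and $\Lambda^3=0$. So $\mathrm{Id}-\cT'(0)$ has a uniformly bounded inverse. The map
\[
X\mapsto X-(\mathrm{Id}-\cT'(0))^{-1}(X-\cT(X))
\]
thus has derivative of norm at most $1/2$ on a ball of fixed radius $r_1$, and its value at $0$ is $o(1)$. The contraction principle gives existence, uniqueness and smallness. The bound on the derivative gives the invertibility.

(2) \emph{The conditions \eqref{geo}.} Define
\[
g^*X:=\big(e^{2\pi i\iota}\eta\circ g,\ e^{2\pi i\iota}\xi\circ g,\ q\circ g\big).
\]
Since $\Phi\circ g=\Phi$, replacing $X$ by $g^*X$ replaces $\zeta$, $\sigma$, $\nabla\zeta\,j$, $v$ and $\beta_1$ by their compositions with $g$. It replaces $F$ by $e^{2\pi i\iota}F\circ g$. The projections $\PP$ and $\PP_0$ commute with rotations, so $\cT$ commutes with $g^*$. By uniqueness, $g^*X=X$. Hence $\zeta\circ g=\zeta$ and $\sigma\circ g=\sigma$.

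Each map $Z(y_1,\cdot)$ is $C^1$-close to the identity on the convex set $\overline D$, so it is an orientation-preserving embedding. Therefore $\zeta$ embeds $M/g$ and $\det\nabla\zeta>0$. Finally, $\rho=|y_\hh|^2+o(1)>\rho_*$ near $\partial D$, so $\tilde p=0$ there. Thus \eqref{geo} holds, and there is a divergence-free field $B$ satisfying \eqref{Bz}.

(3) \emph{The equations \eqref{Lag}.} The identity $q=\cT_3(X)$ says that $\sigma=1/\beta_1$. The identity $\xi=\cT_2(X)$ shows first that $\xi$ is a gradient, and then, by \eqref{PP}, that $\PP\av F=0$. The identity $\eta=\cT_1(X)$ gives $\av\eta=0$, so $\av Z=y_\hh+\xi$ is a gradient. It also gives $\partial_1Z=i\kappa(F-\av F)$, that is,
\begin{equation}\label{defect}
\beta_\hh-\beta_1\partial_1Z=i\kappa\beta_1\av F .
\end{equation}

It remains to show that $\av F=0$. Let $\omega$ be the pullback by $\zeta$ of the flux form of $B$, with components $\omega_{kl}=\det(B\circ\zeta,\partial_k\zeta,\partial_l\zeta)$. It is of class $C^1$ and closed, so
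\[
\partial_1\omega_{23}-\partial_2\omega_{13}+\partial_3\omega_{12}=0 .
\]
Averaging shows that $(\av{\omega_{12}},\av{\omega_{13}})$ is a gradient on $D$. It is therefore orthogonal to $\av F$ in $L^2(D)$. On the other hand, \eqref{Bz} and \eqref{defect} give
\[
\omega_{1l}=\kappa\,\beta_1\det\nabla\Phi(y_1,Z)\ \av F\cdot\partial_lZ\qquad(l=2,3).
\]
Consequently
\[
0=\int_D\av F\cdot\big\langle\beta_1\det\nabla\Phi(y_1,Z)\,\nabla_\hh Z\big\rangle\av F\dd y_\hh .
\]
The averaged matrix is the identity plus $o(1)$, uniformly on $D$. Hence $\av F=0$, and \eqref{defect} is the first equation in \eqref{Lag}.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

We need the following regularity statement, which is proved in Section \ref{sec:reg}.

\begin{pro}\label{pro:reg}
For $m$ sufficiently large, the functions $Z$ and $\sigma$ of Proposition \ref{pro:fix} belong to $C^\infty(M)$.
\end{pro}

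By Section \ref{sec:ref} and Proposition \ref{pro:fix}, undoing the dilation gives a solution of \eqref{FB}. By Proposition \ref{pro:reg}, $\partial\Omega$ is smooth and $J,p\in C^\infty(\overline\Omega)$. Lemma \ref{lem:pot} then shows that $B-H$ is smooth up to $\partial\Omega$ from both sides. The maps $\Phi(y_1,y_\hh+\tau(\xi+\eta))$, $0\leqslant\tau\leqslant1$, provide the isotopy. This proves (1).

The function $\rho$ equals $|y_\hh|^2+o(1)$ in $C^2(\overline D)$, so its Hessian is positive definite. It is invariant under rotation by $2\pi/m$, so its unique critical point is $0$. Also $\rho(0)<\rho_*<\min_{\partial D}\rho$. Hence the levels of $\rho$ with values in $(\rho(0),\rho_*]$ are nested closed convex curves in $D$. The map $\zeta$ sends the cylinders over these curves to nested tori around $\zeta(\R\times\{0\})$. Together with \eqref{prof} and $\det\nabla\zeta=1+o(1)$, this proves (2).

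The field lines are the curves $y_1\mapsto\zeta(y_1,y_\hh)$. For $y_\hh\neq0$ their least period is $L$, because $n$ and $m$ are coprime. The form of $\Phi$ shows that the rotational transform is $n/m$. Finally, $B\circ\zeta=\sigma^{-1}\partial_1\zeta$ gives $U=\av\sigma$, and (3) follows from \eqref{cur}. \qed

\section{Smoothness up to the free boundary}\label{sec:reg}

This section proves Proposition \ref{pro:reg}. We first obtain interior and tangential regularity by the parameter trick, as in Angenent \cite{Ang}. Normal derivatives are then recovered from the closedness of the field lines. Throughout, $X$ is the fixed point, $m$ is fixed and so large that $\|X\|_2<r_1/4$, and $y_\hh=re^{i\theta}$.

\subsection{Interior and tangential regularity}

\begin{lem}\label{lem:tan}
The fixed point $X$ is smooth in $\R\times D$, and $\partial_1^k\partial_\theta^lX\in C^2(M)$ for all $k,l\geqslant0$.
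\end{lem}
\begin{proof}
For small $\tau=(\tau_0,\tau_1,\tau_\hh)\in\R\times\R\times\C$, let
\[
\phi_\tau(y_\hh):=e^{i\tau_0}\frac{y_\hh+\tau_\hh}{1+\overline{\tau_\hh}\,y_\hh},\qquad \varphi_\tau(y):=(y_1+\tau_1,\phi_\tau(y_\hh)),\qquad S_\tau f:=f\circ\varphi_\tau .
\]
The operators $S_\tau^{\pm1}$ have norm at most $2$ on $E^2$. We claim that $(\tau,Y)\mapsto S_\tau\cT(S_\tau^{-1}Y)$ is jointly smooth near $(0,X)$. Conjugation by $S_\tau$ acts on the ingredients of $\cT$ as follows.
\begin{itemize}
\item Each explicit occurrence of $y$ in a smooth function becomes $\varphi_\tau(y)$.
\item The gradient becomes $(\nabla\varphi_\tau)^{-\mathrm T}\nabla$, while $\av\cdot$ and $\cI$ are unchanged.
\item In \eqref{v}, the change of variables multiplies the density by $\det\nabla\varphi_\tau$ and leaves the factor $\chi$ unchanged. The second assertion of Lemma \ref{lem:v} applies.
\item Since $\phi_\tau$ is conformal, $f\mapsto(\nabla\phi_\tau)^{\mathrm T}f\circ\phi_\tau$ is a unitary map of $L^2(D;\R^2)$ that maps each of $\nabla H^1$ and $\nabla H_0^1$ onto itself. So $\PP$ becomes $(\nabla\phi_\tau)^{-\mathrm T}\PP(\nabla\phi_\tau)^{\mathrm T}$, and similarly for $\PP_0$.
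\end{itemize}
Each of these depends smoothly on $\tau$, which proves the claim.

Since $\mathrm{Id}-\cT'(X)$ is invertible, the implicit function theorem gives a smooth branch $Y(\tau)$ of fixed points of $S_\tau\cT S_\tau^{-1}$ with $Y(0)=X$. Then $S_\tau^{-1}Y(\tau)$ is a fixed point of $\cT$ of norm less than $r_1$, so it equals $X$. Thus $\tau\mapsto X\circ\varphi_\tau$ is smooth with values in $E^2$.

Differentiating in $\tau_0$ and $\tau_1$ gives the tangential regularity. For $y\in\R\times D$, the map $\tau\mapsto\varphi_\tau(y)$ is a submersion, which gives the interior regularity.
\end{proof}

\subsection{Proof of Proposition \ref{pro:reg}}

We work in a closed collar $r_*\leqslant r\leqslant1$ on which $\tilde p=0$ and $j=\lambda e_1$. Let $\cR_l$ be the class of $L$-periodic functions on the collar all of whose derivatives in $y_1$ and $\theta$ are of class $C^l$. This class is closed under products, composition with smooth functions, $\partial_1$, $\partial_\theta$, $\av\cdot$ and $\cI$. If $f\in\cR_l$ and $\partial_rf\in\cR_l$, then $f\in\cR_{l+1}$.

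By Lemma \ref{lem:tan}, $Z$ and $\beta_1=1/\sigma$ belong to $\cR_2$. It suffices to prove, for $l\geqslant2$, that
\[
Z,\ \beta_1\in\cR_l\quad\Longrightarrow\quad\partial_rZ,\ \partial_r\beta_1\in\cR_l .
\]

Put $u:=B\circ\zeta=\beta_1\partial_1\zeta\in\cR_l$. The pullback of $\curl B=J$ is $\sum_k\mathrm du_k\wedge\mathrm d\zeta_k=\lambda r\,\mathrm dr\wedge\mathrm d\theta$. Thus any two vector fields $Y$ and $Y'$ satisfy
\begin{equation}\label{cauchy}
Yu\cdot Y'\zeta-Y'u\cdot Y\zeta=\lambda r\,(\mathrm dr\wedge\mathrm d\theta)(Y,Y').
\end{equation}
The equation $\Div B=0$ says that $\mu:=\beta_1\det(\partial_1\zeta,\partial_r\zeta,\partial_\theta\zeta)$ does not depend on $y_1$. Decompose
\begin{equation}\label{dec}
\partial_r\zeta=\mu\nu+f\,\partial_\theta\zeta+f_1\,\partial_1\zeta,\qquad \nu:=\frac{\partial_\theta\zeta\times\partial_1\zeta}{\beta_1|\partial_\theta\zeta\times\partial_1\zeta|^2}\in\cR_l,
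\end{equation}
where $f$ and $f_1$ are $L$-periodic and of class $C^1$. Let
\[
Y:=\partial_r-f\partial_\theta-f_1\partial_1,\qquad T:=\partial_\theta-\frac{\partial_\theta\zeta\cdot\partial_1\zeta}{|\partial_1\zeta|^2}\,\partial_1 .
\]
Then $T\zeta\perp\partial_1\zeta$ and $Y\zeta=\mu\nu$. Differentiating the last identity in $y_1$ gives
\[
Y\partial_1\zeta=\mu\,\partial_1\nu+\partial_1f\,\partial_\theta\zeta+\partial_1f_1\,\partial_1\zeta .
\]
Hence \eqref{cauchy}, applied to $(Y,T)$, becomes
\begin{equation}\label{shear}
\partial_1f+\mu W=\frac{\lambda r}{\beta_1|T\zeta|^2},\qquad W:=\frac{\beta_1\partial_1\nu\cdot T\zeta-Tu\cdot\nu}{\beta_1|T\zeta|^2}\in\cR_l .
\end{equation}
Averaging gives $\mu\av W=\lambda r\av{\beta_1^{-1}|T\zeta|^{-2}}$. The right side never vanishes, because $\lambda\neq0$. So $\av W$ never vanishes and $\mu\in\cR_l$. Then \eqref{shear} gives $f-\av f=\cI\partial_1f\in\cR_l$.

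In the chart $\Phi$, the identity \eqref{dec} reads
\[
(0,\partial_rZ)=\mu\,(\nabla\Phi)^{-1}\nu+f\,(0,\partial_\theta Z)+f_1\,(1,\partial_1Z).
\]
The first component gives $f_1\in\cR_l$. The others then give
\begin{equation}\label{last}
\partial_rZ-\av f\,\partial_\theta Z\in\cR_l .
\end{equation}
Since $\av Z$ is a gradient,
\[
\partial_r\av Z\cdot ie^{i\theta}=r^{-1}\partial_\theta\av Z\cdot e^{i\theta}\in\cR_l .
\]
Also $\partial_\theta\av Z\cdot ie^{i\theta}=r(1+o(1))\neq0$. Averaging \eqref{last} and taking the component along $ie^{i\theta}$ therefore gives $\av f\in\cR_l$. Hence $\partial_rZ\in\cR_l$.

Finally, \eqref{cauchy} applied to $(\partial_r,\partial_1)$ gives
\[
|\partial_1\zeta|^2\,\partial_r\beta_1=\partial_1u\cdot\partial_r\zeta-\beta_1\,\partial_1\partial_r\zeta\cdot\partial_1\zeta\in\cR_l .
\]
This completes the induction. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:coil}

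We first construct admissible field lines of every knot type. The computation is a near-axis expansion in the manner of Mercier \cite{Mer}.

\begin{lem}\label{lem:ex}
Let $\Gamma$ be a real analytic embedded closed curve of length $2\pi$. Suppose that the holonomy of its normal bundle is a rotation by an irrational multiple of $2\pi$. Then $\Gamma$ is an admissible field line of a vacuum field defined near $\Gamma$, and $w$ is the mean square curvature of $\Gamma$.
\end{lem}
\begin{proof}
Let $s$ be arclength, and let $z$ be the normal coordinates in a parallel frame. The metric is $(1-k\cdot z)^2\mathrm ds^2+|\mathrm dz|^2$, where $k(s)$ is the curvature vector. The function
\[
u_0:=s-\tfrac18(k'\cdot z)|z|^2
\]
has a single-valued analytic gradient near $\Gamma$. Since $\Delta_z((k'\cdot z)|z|^2)=8k'\cdot z$, we have $\Delta u_0=O(|z|^2)$.

By the Cauchy--Kovalevskaya theorem, we can solve $\Delta u_1=-\Delta u_0$ near $\Gamma$ with zero Cauchy data on a closed analytic ribbon containing $\Gamma$. On the ribbon, the equation shows that the second and third normal derivatives of $u_1$ are $O(|z|^2)$ and $O(|z|)$, respectively. Hence $u_1=O(|z|^4)$. The flow of the vacuum field $H^0:=\nabla(u_0+u_1)$ is
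\begin{align*}
\dot s&=1+2k\cdot z+3(k\cdot z)^2+O(|z|^3),\\
\dot z&=-\tfrac18\big(k'|z|^2+2(k'\cdot z)z\big)+O(|z|^3).
\end{align*}
Its linearized return map is the holonomy, so $\iota_0$ is irrational.

Since the holonomy is a nontrivial rotation, there is a normal vector field $a$ along $\Gamma$ with $a'=k$. The variable $\tilde s:=s-2a\cdot z$ satisfies
\[
\dot{\tilde s}=1-(k\cdot z)^2-2a\cdot\dot z+O(|z|^3).
\]
The mean of the quadratic terms over $\arg z$ is $\frac12(a\cdot k'-|k|^2)|z|^2$. By Lemma \ref{lem:nf} and an integration by parts, $w=\frac1{2\pi}\int_0^{2\pi}|k|^2\dd s>0$.
\end{proof}

Every knot type contains such a curve. Start from an analytic representative that is not a circle, with unit tangent $\mathbf t$. Under a variation $\dot\Gamma$, the holonomy angle changes at the rate $\pm\int(\mathbf t\times\mathbf t')\cdot\dot\Gamma'\dd s$. The vector $\mathbf t\times\mathbf t'$ is not constant, so this rate is nonzero for $\dot\Gamma=(\mathbf t\times\mathbf t')'$. A small variation in this direction makes the angle an irrational multiple of $2\pi$, and a dilation normalizes the length.

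\begin{lem}\label{lem:runge}
Let $O_0$ be an open tubular neighbourhood of $\Gamma$ with smooth boundary, and let $H^0$ be a vacuum field near $\overline{O_0}$. Then $H^0$ is a uniform limit on $\overline{O_0}$ of fields of coil systems lying in $\R^3\setminus\overline{O_0}$.
\end{lem}
\begin{proof}
On a slightly larger solid torus, $H^0$ has a vector potential. Cutting off this potential gives a smooth, compactly supported, divergence-free field equal to $H^0$ near $\overline{O_0}$. That field is the Biot--Savart field $\mathrm{BS}(J_0)$ of its curl $J_0$. The current $J_0$ is divergence-free and compactly supported in $\R^3\setminus\overline{O_0}$.

Let a vector measure $\mathfrak m$ on $\overline{O_0}$ annihilate the field of every coil in $\R^3\setminus\overline{O_0}$. The operator $\mathrm{BS}$ is symmetric, so $\mathrm{BS}(\mathfrak m)$ has zero circulation along all embedded loops in that set. By approximation it has zero circulation along all loops there, so it is a gradient there. Consequently
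\[
\int H^0\cdot\mathrm d\mathfrak m=\int J_0\cdot\mathrm{BS}(\mathfrak m)\dd x=0 .
\]
By the Hahn--Banach theorem, $H^0$ lies in the closed span of the fields of single coils. A small displacement makes finitely many coils disjoint.
\end{proof}

To prove Theorem \ref{thm2}, take $\Gamma$ and $H^0$ from Lemma \ref{lem:ex}, a thin tube $O_0$ around $\Gamma$, and one convergent with $m\geqslant m_0$. Lemma \ref{lem:runge} gives a coil system with $\sup_{O_0}|H-H^0|\leqslant\delta^2/2$. This system and all nearby ones satisfy \eqref{err}, so Theorem \ref{thm1} applies to them. \qed

\appendix
\section{Analytic tools}
\renewcommand{\thesection}{A}

In this appendix, constants depend only on the data of the lemma in which they occur. The first lemma is a standard normal form.

\begin{lem}\label{lem:nf}
Let $\Gamma$ be an orbit of least period $2\pi$ of a smooth divergence-free field. Suppose that its linearized return map has eigenvalues $e^{\pm2\pi i\iota_0}$ with $\iota_0$ irrational. Then, for a suitable sign of $\iota_0$, there are coordinates $\Psi$ with $\det\nabla\Psi(s,0)=1$ in which \eqref{nf} holds.

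Moreover, suppose that in some coordinates with Jacobian one on $\Gamma$ we have $\dot s=1+O(|z|^2)$ and $\dot z=i\iota_0z+O(|z|^2)$. Then one may take for $-w|z|^2$ the mean over $s$ and $\arg z$ of the quadratic part of $\dot s$.
\end{lem}
\begin{proof}
Take positively oriented tubular coordinates in which $s$ is the time along $\Gamma$. By Floquet's theorem, an orientation-preserving periodic linear change of $z$ gives $\dot s=1+O(|z|)$ and $\dot z=i\iota_0z+O(|z|^2)$. The field is divergence-free, so the Jacobian is constant on $\Gamma$. We rescale $z$ to make it one.

A term $c(s)z^a\bar z^b$ in $\dot s$ or $\dot z$ is removed, up to higher order, by adding $f(s)z^a\bar z^b$ to $s$ or $z$, where $f'+il\iota_0f=-c$. Here $l=a-b$ for $\dot s$, and $l=a-b-1$ for $\dot z$. This equation has a periodic solution if $l\neq0$, and also if $l=0$ and $c$ has mean zero.

We remove, in this order, the linear terms of $\dot s$, the quadratic terms of $\dot z$, and the quadratic terms of $\dot s$. Only the mean of the coefficient of $|z|^2$ in $\dot s$ remains. None of these steps changes the Jacobian on $\Gamma$, and the second does not change the quadratic part of $\dot s$.
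\end{proof}

\begin{lem}[Volume potentials; see \cite{Mir} and {\cite[Chapter 7]{DLM}}]\label{lem:pot}
Let $Q\subset\R^d$ be a bounded open set with smooth boundary, let $Q'$ be a ball containing $\overline Q$, and let $l\geqslant0$. For $f\in C^{l,1/2}(\overline Q)$, the field $K*(1_Qf)$ is continuous on $\R^d$. Its norms in $C^{l+1,1/2}(\overline Q)$ and $C^{l+1,1/2}(\overline{Q'}\setminus Q)$ are bounded by $c\|f\|_{C^{l,1/2}(\overline Q)}$.
\end{lem}

Results on the smooth dependence of potentials on the domain are well known; see \cite{DLM}. We prove the version we need by means of the operators $\Div_\cA$ and $\curl_\cA$ used in \cite{JJZ}.

\begin{lem}\label{lem:K}
Let $Q\subset\R^d$, $d=2,3$, be a smooth bounded domain, and let $\mathcal G$ be a compact set of invertible matrices. Put
\[
\cK_Q(\zeta)f(y):=\int_QK\big(\zeta(y)-\zeta(y')\big)f(y')\dd y' .
\]
There is $r>0$ with the following property. On the set of $\zeta$ within distance $r$ in $C^{2,1/2}(\overline Q)$ of an affine map with linear part in $\mathcal G$, the map
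\[
\zeta\mapsto\cK_Q(\zeta)\in\mathcal L\big(C^{1,1/2}(\overline Q),C^{2,1/2}(\overline Q)\big)
\]
is smooth, and it is bounded together with its first two derivatives.
\end{lem}
\begin{proof}
Adding a constant to $\zeta$ has no effect. By compactness and a linear change of variables, it suffices to prove smoothness near $\zeta=\mathrm{id}$.

Fix a ball $Q'\supset\overline Q$. Extend $\zeta-\mathrm{id}$ by a bounded linear operator to a $C^{2,1/2}$ function compactly supported in $Q'$. Then $\zeta$ is a diffeomorphism of $\R^d$. Put $\cA:=(\nabla\zeta)^{-\mathrm T}$. For a matrix function $A$, write, with summation over repeated indices,
\[
\Div_Av:=A_{kl}\partial_lv_k,\qquad(\curl_Av)_{jk}:=A_{jl}\partial_lv_k-A_{kl}\partial_lv_j .
\]

The formula for $\cK_Q(\zeta)f$ now defines a field $v\in H^1_{\mathrm{loc}}(\R^d)$ that tends to zero at infinity. With $c_d:=|\mathbb S^{d-1}|$, it satisfies
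\[
\Div_\cA v=c_d1_Qf/\det\nabla\zeta,\qquad\curl_\cA v=0 .
\]
In particular, $\Div v$ and $\curl v$ are supported in $Q'$. The identity $\Delta v_k=\partial_k\Div v+\partial_j(\curl v)_{jk}$ and Liouville's theorem give
\begin{equation}\label{neu}
v=K*(1_Qf/\det\nabla\zeta)+\mathcal S(\cA-I)v,
\end{equation}
where
\[
(\mathcal S(A)v)_k:=-c_d^{-1}\big(K_k*(1_{Q'}\Div_Av)+K_j*(1_{Q'}\curl_Av)_{jk}\big).
\]

Let $\mathcal V\subset H^1(Q')$ be the Banach space of continuous fields on $\overline{Q'}$ that are of class $C^{2,1/2}$ on both $\overline Q$ and $\overline{Q'}\setminus Q$. The linear map $A\mapsto\mathcal S(A)$ is bounded from $C^{1,1/2}(\overline{Q'})$ to $\mathcal L(H^1(Q'))$, by the $L^2$ estimate for the Newtonian potential. It is also bounded into $\mathcal L(\mathcal V)$, by Lemma \ref{lem:pot} applied to $Q$ and to $Q'\setminus\overline Q$.

For $\zeta$ near the identity, \eqref{neu} therefore has a unique solution in $H^1(Q')$, and its Neumann series converges in $\mathcal V$. Thus
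\[
v=\big(\mathrm{Id}-\mathcal S(\cA-I)\big)^{-1}K*(1_Qf/\det\nabla\zeta).
\]
This operator from $C^{1,1/2}(\overline Q)$ to $\mathcal V$ depends smoothly on $\zeta$.
\end{proof}

The last lemma is a Lagrangian form of Kelvin's classical linearization at the Rankine vortex \cite{Kel}.

\begin{lem}\label{lem:rank}
The map $\cC(Z)=\pi^{-1}\cK_D(Z)1$ satisfies
\[
\cC(\mathrm{id})=\mathrm{id},\qquad\cC'(\mathrm{id})\xi=\xi-(\PP+\PP_0)\xi .
\]
\end{lem}
\begin{proof}
Let $Z_t=\mathrm{id}+t\xi$ and $V_t(x):=\pi^{-1}\int_DK(x-Z_t(y))\dd y$. Convolution with $\pi^{-1}K$ is the operator $2\nabla\Delta^{-1}$. By radial symmetry, $V_0(x)=x$ in $D$, which is the first identity.

On compact subsets of $D$ we have $V_t=\cC(Z_t)\circ Z_t^{-1}$. Differentiating at $t=0$ in the sense of distributions gives
\[
\cC'(\mathrm{id})\xi-\xi=-2\nabla\Delta^{-1}\Div(1_D\xi)\quad\text{in }D .
\]
We evaluate the right side on the three orthogonal components of $\xi$.
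\begin{itemize}
\item If $\PP\xi=0$, then $\Div(1_D\xi)=0$, and the right side vanishes.
\item If $\xi=\nabla\psi$ with $\psi=0$ on $\partial D$, then $1_D\xi=\nabla(1_D\psi)$, and the right side is $-2\xi$.
\item If $\xi=\nabla\psi$ with $\psi$ harmonic and $\psi(0)=0$, extend $\psi$ outside $D$ by $\psi(x/|x|^2)$. The extension decays at infinity and has Laplacian $2\Div(1_D\xi)$. So the right side is $-\xi$.
\end{itemize}
In each case the result equals $-(\PP+\PP_0)\xi$.
\end{proof}

\end{document}
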